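\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\epsilon}
\newcommand{\al}{\alpha}
\newcommand{\im}{\mathrm{i}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Re}{\operatorname{Re}}

\title{\bf McLean instabilities of deep water Stokes waves:\\
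a short proof in Lagrangian coordinates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.}
Berti, Maspero and Radakovic have described the three-dimensional unstable
spectrum of small deep water Stokes waves around the McLean curves of orders
$2$ and $3$. We give a short, self-contained proof of their theorem, with no
computer algebra. The proof covers every order $p\ge2$, and shows that each
McLean curve splits into disjoint curves which bound a region of instability.
It has three ingredients: ($i$) the Lagrangian parametrization of the free
surface, which turns the spectral problem into a scalar pencil with an almost
constant coefficient; ($ii$) a single $2\times2$ Schur complement, valid along
the whole curve, the Benjamin--Feir point included; ($iii$) a quadratic identity
for the Dirichlet--Neumann operator, which writes the resonant coupling as a sum
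of terms of one sign.

{\footnotesize\tableofcontents}

\section{Introduction}

The periodic traveling waves found by Stokes \cite{Stokes}, and constructed
rigorously by Nekrasov and Levi-Civita \cite{LC}, are unstable in deep water
however small their amplitude. Perturbations along the direction of propagation
produce the Benjamin--Feir instability \cite{BF}, proved in \cite{NS} (after
\cite{BrM} in finite depth) and described completely in \cite{BMV1}. They also
produce high-frequency ``isolas'' \cite{DO}. In deep water the first isola was
obtained in \cite{BMV4}; for finite depth see \cite{HY,BCMV}.

Perturbations which also depend on the transverse variable were studied
numerically by McLean \cite{Mc}, who located the instability along a sequence of
resonance curves. Rigorous results near particular points of these curves are in
\cite{CNS} and, in finite depth, in \cite{JRSY}. The global picture around the
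first two curves is the main result of Berti, Maspero and Radakovic
\cite[Theorem 1.1]{BMR}. Our aim is a simpler proof of that result.

\smallskip
Let $\cL(\al,\mu,\e)$ be the water waves operator linearized at the Stokes wave
of amplitude $\e$, acting on Bloch waves with transverse wave number $\al$ and
longitudinal Floquet exponent $\mu$, see \eqref{L}. Fix an integer $p\ge2$ and
set, for $n\in\Z$,
\begin{equation}\label{symbols}
k:=\mu-\lceil p/2\rceil\,,\qquad k_n:=k+n\,,\qquad
\kappa_n:=(k_n^2+\al^2)^{1/2}\,,\qquad \omega_n^\pm:=k_n\pm\sqrt{\kappa_n}\,.
\end{equation}
The eigenvalues of $\cL(\al,\mu,0)$ are the numbers $\im\omega_n^\pm$. The two
eigenvalues $\im\omega_0^+$ and $\im\omega_p^-$ collide on the \emph{McLean curve}
\[
\cM^{(p)}:=\{m=0\}\,,\qquad
m(\al,\mu):=\omega_p^--\omega_0^+=p-\sqrt{\kappa_0}-\sqrt{\kappa_p}\,.
\]
This is a figure eight through the origin if $p=2$, and a simple closed curve if
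$p\ge3$. We call \emph{tips} its two points with $\al=0$ and $k=(p-1)^2/4$ or
$k=-(p+1)^2/4$. For $p=2$ they are $(0,\pm\frac54)$.

\begin{itemize}
\item {\sc Question:} {\it For small $\e\ne0$, where does the colliding pair
leave the imaginary axis, and how far does it go?}
\end{itemize}

There are three obstacles.
\begin{itemize}
\item[i)] {\sc Singular parameters.} The operator is not analytic in $(\al,\mu)$
at the points of $\{0\}\times\Z$. In \cite{BMR} this is handled by a conformal
flattening and elliptic theory in exponentially weighted spaces.
\item[ii)] {\sc The origin.} Four eigenvalues collide at $(0,0)\in\cM^{(2)}$. In
\cite{BMR} a $4\times4$ Kato reduction is block-diagonalized in three steps, and
then matched with a $2\times2$ reduction along the rest of the curve.
\item[iii)] {\sc The coupling.} The coefficient which couples the two modes must
be shown not to vanish. In \cite{BMR} this rests on a resultant computed by
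Mathematica, on the fourth order expansion of \cite{BMV4}, and on the third order
expansion of \cite{CNS}.
\end{itemize}
None of these tools is used in our proof of the following result.

\begin{theorem}\label{main}
Let $p\ge2$. There are a compact neighborhood $K$ of $\cM^{(p)}$ and $\e_p>0$
such that, for $(\al,\mu)\in K$ and $|\e|\le\e_p$, the pair
$\im\omega_0^+,\im\omega_p^-$ continues to a pair of eigenvalues $\lambda_\pm$ of
$\cL(\al,\mu,\e)$. If $\e\ne0$, the unstable region
\[
\cU_\e:=\big\{(\al,\mu)\in K\ :\ \Re\lambda_+>0\,,\ \lambda_-=-\overline{\lambda_+}\big\}
\]
is not empty, and it converges to $\cM^{(p)}$ in the Hausdorff distance as
$\e\to0$. In $K\setminus\cU_\e$ both eigenvalues are purely imaginary. The region
$\cU_\e$ lies between two perturbed McLean curves,
\[
\partial\,\cU_\e=\cM_+(\e)\cup\cM_-(\e)\,,\qquad \cM_+(\e)\cap\cM_-(\e)=\emptyset\,.
\]
$\bullet$ If $p=2$, then $\cM_+(\e)$ consists of two simple loops, which meet
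only at the origin and are analytic elsewhere. Near the origin it is the cross
$|\mu|=\sqrt2\,|\al|\,(1+\mathsf f(|\al|,\e))$, with $\mathsf f$ analytic and
$\mathsf f(0,0)=0$. The set $\cM_-(\e)$ consists of two simple closed analytic
curves, one inside each loop.
\\[1mm]
$\bullet$ If $p\ge3$, then $\cM_\pm(\e)$ are simple closed analytic curves, and
$\cM_-(\e)$ is inside $\cM_+(\e)$.
\\[1mm]
$\bullet$ One has $\Re\lambda_+\lesssim|\e|^p$ in $\cU_\e$. There is a set
$\cT(\e)\subset\cU_\e$, made of simple closed analytic curves (two if $p=2$, one
if $p\ge3$), on which
\begin{equation}\label{growth}
\Re\lambda_+\simeq|\e|^p\big(\e^2+\mathtt d^{2p}\big)\,,\qquad
\mathtt d:=\text{distance from $(\al,\mu)$ to the tips}\,.
\end{equation}
Near each tip $\cT(\e)$ crosses the axis $\al=0$, and at the crossing
\begin{equation}\label{Gamma}
\Re\lambda_+=\Gamma_p|\e|^{p+2}\big(1+O(\e^2)\big)\,,\qquad
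\Gamma_2:=\frac{37\sqrt3}{512}\,,\qquad
\Gamma_p:=\frac{\sqrt{p^2-1}}{4\,p!}\quad(p\ge3)\,.
\end{equation}
\end{theorem}

Here $\lesssim$ and $\simeq$ denote one-sided and two-sided bounds with positive
constants depending only on $p$. We add two comments.
\\[1mm]
{\sc 1. Comparison with \cite{BMR}.} The cases $p=2,3$ contain
\cite[Theorem 1.1]{BMR}. There the growth rate $\simeq|\e|^p$ is meant outside
small discs around finitely many points, see \cite[Section 2.3]{BMR}; by
\eqref{growth} only the tips have to be removed. For $p=3$, the finite
intersection allowed in \cite{BMR} turns out to be empty. We do not reprove the
symplectic $4\times4$ normal form of \cite[Section 2.2]{BMR}, which is not part
of that theorem.
\\[1mm]
{\sc 2. Longitudinal isolas.} The value of $\Gamma_2$ is the one found in
\cite{BMV4}. For $p\ge3$, formula \eqref{Gamma} gives in deep water a
longitudinal instability of the size $\e^{p+2}$ conjectured in \cite{BCMV}.

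\smallskip
We now outline the proof and indicate the origin of its ideas.
\\[1mm]
$\bullet$ {\sc Lagrangian coordinate.} We parametrize the surface by the travel
time of a fluid particle. The eigenvalue problem becomes the scalar equation
$\cG v=(D-\omega)g^{-1}(D-\omega)v$, where $\cG$ is the Dirichlet--Neumann
operator and $g$ is constant up to $O(\e^3)$. Cutting the fluid at depth one
isolates the singularity of $\cG$ in a single number, which settles i). The
equation \eqref{ode} for the surface is the steady form of the Lagrangian
formulation used by Wu \cite{Wu}, and the closeness of Stokes waves to Gerstner's
trochoid is classical. Stokes waves are studied in related coordinates in
\cite{ChenSu}.
\\[1mm]
$\bullet$ {\sc One reduction (Part \ref{partI}).} Near the origin the two
relevant eigenvalues have size $O(\rho)$, where $\rho=|(\al,\mu)|$. For such
eigenvalues the constant mode can be eliminated together with all the
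non-resonant ones, after dividing one column by $\rho$. This settles ii).
Polar coordinates at the origin are used in \cite{JRSY,BMR}. A pencil reduction
on this scale, based like Section \ref{secBF} on the translation mode, appears
for longitudinal perturbations of compressible waves in \cite{HLW}.
\\[1mm]
$\bullet$ {\sc Positivity (Part \ref{partII}).} The leading coupling involves
only the highest harmonic of each Taylor coefficient. This principle, and the
class $\cF$ below, come from \cite{BCMV}. We test $\cG$ on exact exponential
solutions, as in McLean's numerical scheme, and find for these harmonics a
recursion with positive coefficients. Together with a short computation at the
tips, this settles iii). For $p=2$ the leading coupling was computed formally by
Longuet-Higgins \cite{LH}. The factorization of the discriminant, the curve
$\cT(\e)$, and the observation that the perturbed curves avoid the singular tips
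are adapted from \cite{BMR}.

\smallskip
From the water waves literature we use only the existence of analytic Stokes
waves and the form of the linearized equations.

\section{Main results}

{\bf Stokes waves.} The fluid fills $\{z<\eta\}$ and gravity equals $1$. We
denote by $\psi$ the trace of the velocity potential $\Phi$ and by $G(\eta)$ the
Dirichlet--Neumann operator. A wave $(\eta(x),\psi(x))$ traveling with speed $c$
solves
\begin{equation}\label{steady}
c\eta_x+G(\eta)\psi=0\,,\qquad
c\psi_x-\eta-\tfrac12\psi_x^2+\frac{(G(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)}=0\,.
\end{equation}
In terms of the surface velocity $(V,B):=(\Phi_x,\Phi_z)|_{z=\eta}$ these
equations read
\begin{equation}\label{bernoulli}
B=(V-c)\eta_x\,,\qquad \tfrac12\big((V-c)^2+B^2\big)+\eta=\tfrac12c^2\,.
\end{equation}

\begin{theorem}\label{stokes}
{\bf (Stokes waves, \cite[Theorem 1.3]{BMV2})} The small nontrivial
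$2\pi$-periodic solutions of \eqref{steady} with $\eta$ even, $\psi$ odd and $c$
near $1$ form a unique curve. It is parametrized by the component $\e$ of
$(\eta,\psi)$ along $(\cos x,\sin x)$, it is real analytic jointly in $(x,\e)$,
and $(\eta,\psi)=\e(\cos x,\sin x)+O(\e^2)$, $c=1+O(\e^2)$.
\end{theorem}

By uniqueness, changing $\e$ into $-\e$ translates the wave by $\pi$.
\\[1mm]
{\bf Linearization.} In the moving frame and in Alinhac's good unknown, the
linearized operator is (see \cite[Section 2.2]{CNS})
\begin{equation}\label{L}
\cL=\begin{pmatrix}\partial_x\circ(c-V)&G(\eta)\\
-1+(c-V)B_x&(c-V)\partial_x\end{pmatrix}.
\end{equation}
The operator $\cL(\al,\mu,\e)$ is its restriction to pairs
$e^{\im\al y}(u(x),v(x))$, where $u,v$ are locally $H^1$ and
\emph{quasi-periodic}: $u(x+2\pi)=e^{2\pi\im\mu}u(x)$, and likewise for $v$. In
\cite{BMR} this operator is further conjugated by a change of the variable $x$,
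which does not affect its eigenvalues.
\\[1mm]
{\bf Lagrangian coordinate.} Define $X(\tau)$ by
\[
\nu X'=c-V(X)\,,\qquad X(0)=0\,,
\]
where the constant $\nu=1+O(\e^2)$ is chosen so that $X(\tau+2\pi)=X(\tau)+2\pi$.
Put
\[
Y:=\eta(X)\,,\qquad Z:=X+\im Y\,,\qquad
g:=\frac{1+\nu^2Y''}{\nu^2X'}\,,\qquad D:=-\im\partial_\tau\,.
\]
The function $X$ is odd, while $Y$ and $g$ are even. From now on $V,B$ are also
regarded as functions of $\tau$. By \eqref{bernoulli} we have $B=-\nu Y'$ and
$\frac12\nu^2|Z'|^2+Y=\frac12c^2$. Differentiating the last relation gives
$X''=-gY'$. Together with $Y''=gX'-\nu^{-2}$ this means
\begin{equation}\label{ode}
DZ'=gZ'-\nu^{-2}\,,\qquad D\bar Z'=\nu^{-2}-g\bar Z'\,.
\end{equation}

Given a quasi-periodic $v(\tau)$, let $\phi(x,z)$ be the bounded quasi-periodic
solution of $\Delta\phi=\al^2\phi$ in $\{z<\eta\}$ with $\phi(X,Y)=v$. The
\emph{fiber Dirichlet--Neumann operator} is $\cG v:=X'\phi_z-Y'\phi_x$, evaluated
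at $(X,Y)$. Since $Dv=-\im(X'\phi_x+Y'\phi_z)$,
\begin{equation}\label{GD}
(\cG+D)v=\bar Z'\,(\phi_z-\im\phi_x)\,,\qquad
(\cG-D)v=Z'\,(\phi_z+\im\phi_x)\,.
\end{equation}

\begin{lemma}\label{pencil}
{\bf (Scalar pencil)} The number $\lambda=\im\nu\omega$ is an eigenvalue of
$\cL(\al,\mu,\e)$ if and only if the operator
\[
P:=\cG-(D-\omega)\,g^{-1}(D-\omega)\ :\ H^1\to H^{-1}
\]
has a nontrivial kernel.
\end{lemma}

\begin{proof}
We have $(c-V)\partial_x=\nu\partial_\tau$ and
$1-(c-V)B_x=1+\nu^2Y''=\nu^2gX'$. In the unknowns $\tilde u=X'\,u\circ X$ and
$v\circ X$ the eigenvalue equation becomes
\[
\cG v=-\im\nu(D-\omega)\tilde u\,,\qquad \nu g\tilde u=\im(D-\omega)v\,.
\]
Eliminating $\tilde u$ gives $Pv=0$. Conversely, if $v\in H^1$ and $Pv=0$, then
$\cG v\in L^2$. Hence $v\in H^2$ and $\tilde u\in H^1$.
\end{proof}

We identify operators with their matrices $A_{ln}=\langle Ae_n,e_l\rangle$ in the
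basis $e_n:=e^{\im k_n\tau}$, which is orthonormal for the mean over a period.
In this way all the spaces become independent of $\mu$.

\subsection{Unperturbed spectrum and McLean curves}

At $\e=0$ the pencil is diagonal, with entries
\[
P_n:=\kappa_n-(k_n-\omega)^2=(\omega_n^+-\omega)(\omega-\omega_n^-)\,.
\]
We write $\rho:=(\al^2+\mu^2)^{1/2}$.

\begin{lemma}\label{mclean}
{\bf (McLean curves)}
($i$) The function $m$ is analytic near $\cM^{(p)}$. If $p\ge3$, then $\cM^{(p)}$
is a simple closed curve on which $\nabla m\ne0$, and it meets $\{\al=0\}$ only
at the tips. If $p=2$, it consists of two loops, one on each side of $\{\mu=0\}$,
joined at the origin. It meets $\{\al=0\}$ only at the tips and at the origin,
$\nabla m\ne0$ on it except at the origin, and
\begin{equation}\label{m2}
m=\tfrac14\mu^2-\tfrac12\al^2+O(\rho^4)\,.
\end{equation}
For small $a>0$ the set $\{m=a\}$ then consists of two simple closed curves, one
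inside each loop.

($ii$) On $\cM^{(p)}$, for $\omega=\omega_0^+=\omega_p^-$, we have $P_n>0$ if
$0<n<p$, and $P_n<0$ if $n<0$ or $n>p$. The only exception is $P_1=0$ at the
origin when $p=2$.
\end{lemma}

The elementary proof is in Appendix \ref{appM}.

\subsection{Regularity of the fiber Dirichlet--Neumann operator}

\begin{definition}\label{defF}
{\bf (Class $\cF$)} A formal series of matrices $A=\sum_{j\ge0}\e^jA^{(j)}$
belongs to $\cF$ if $A^{(j)}_{ln}=0$ unless $|l-n|\le j$ and $l-n\equiv j$ mod
$2$. Its \emph{top part} is the lower triangular matrix $A^\sharp$ with entries
$A^\sharp_{ln}:=A^{(l-n)}_{ln}$, $l\ge n$.
\end{definition}

The class $\cF$ is closed under products, and under inversion when the diagonal
matrix $A^{(0)}$ is invertible. Moreover $(AB)^\sharp=A^\sharp B^\sharp$. Hence
Schur complements stay in $\cF$, and taking them commutes with taking top parts.
A periodic function, seen as a multiplication operator, is in $\cF$ exactly when
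it is a formal power series in
\[
w:=\e\,e^{\im\tau}\,,\qquad \bar w:=\e\,e^{-\im\tau}\,.
\]
Its top part is obtained by setting $\bar w=0$ and reading $w$ as the shift
$e_n\mapsto e_{n+1}$.

\begin{proposition}\label{DN}
{\bf (Fiber Dirichlet--Neumann operator)} Let $(\al,\mu)$ vary in a bounded set
and let $\e$ be small. Then $\cG:H^{1/2}\to H^{-1/2}$ is analytic in
$(\al,\mu,\e)$ away from $\{0\}\times\Z$. Near a point of $\{0\}\times\Z$ it is an
analytic function of $(\al^2,\mu,\varkappa,\e)$, evaluated at
$\varkappa=$ the distance from $(\al,\mu)$ to that point. Its matrix is real,
symmetric, and belongs to $\cF$.
\end{proposition}

This is proved in Appendix \ref{appDN}. The exact solutions
$e^{\im k_nx+\kappa_nz}$ have the traces
\[
\phi_n:=e^{\im k_nX+\kappa_nY}\,.
\]
They are the columns of a real matrix $E=I+O(\e)\in\cF$. With
$\kappa:=\diag(\kappa_n)$, formulas \eqref{GD} give
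\begin{equation}\label{GE}
(\cG+D)E=\bar Z'E\,(\kappa+D)\,,\qquad (\cG-D)E=Z'E\,(\kappa-D)\,.
\end{equation}
All that we need about the Stokes wave is in the next statement, proved in
Appendix \ref{appS}.

\begin{proposition}\label{trochoid}
{\bf (Stokes waves in the Lagrangian coordinate)} The functions $X-\tau$, $Y$ and
$g$ belong to $\cF$, and
\[
Z\equiv\tau+\im w\,,\quad Z'\equiv1-w\,,\quad \bar Z'\equiv1\pmod{\bar w}\,,
\qquad\quad g\equiv1+\e^2e^{w}\pmod{\bar w^2}\,.
\]
\end{proposition}

\subsection{The reduced equation}

Let $K:=\{|m|\le\delta\}$. It shrinks to $\cM^{(p)}$ as $\delta\to0$. For small
$\delta$ it meets $\{0\}\times\Z$ only at the origin if $p=2$, only at the tips
if $p$ is odd, and nowhere otherwise. If $p=2$ we use the polar coordinates
$(\al,\mu)=\rho(\sin\theta,\cos\theta)$ and replace the origin by the circle
$\{\rho=0\}$. This turns $K$ and $\cM^{(2)}$ into compact sets $\hat K$ and
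$\hat\cM$, both containing that circle. If $p\ge3$ we put $\hat K:=K$ and
$\hat\cM:=\cM^{(p)}$.

\begin{definition}
{\bf (Regular functions)} A function of $(\al,\mu)\in\hat K$, and possibly of
other variables, is \emph{regular} if it is analytic, with two provisos. Near
$\{\rho=0\}$, for $p=2$, analyticity refers to $(\rho,\theta)$. Near a tip, for
$p$ odd, the function is analytic in $(\al,\mu,\varkappa)$ and is evaluated at
$\varkappa=$ the distance to the tip. We write $\cO(\e^j)$ and $\cO(\rho^j)$ for
$\e^j$ and $\rho^j$ times a regular function.
\end{definition}

Regular functions are Lipschitz when $p\ge3$. We look for eigenvalues
$\lambda=\im\nu\omega$ with
\begin{equation}\label{window}
\omega=\omega_*+\ell s\,,\quad |s|\le s_0\,,\qquad
\omega_*:=\tfrac12(\omega_0^++\omega_p^-)\,,\qquad
\ell:=\begin{cases}\rho&\text{if }p=2\,,\\ 1&\text{if }p\ge3\,.\end{cases}
\end{equation}

\begin{theorem}\label{reduced}
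{\bf (Reduced equation)} Let $\delta$, $s_0$ and $|\e|$ be small. There are
regular functions $q,t,b$ of $(\al,\mu,s,\e)$, real for real $s$, such that for
$\ell>0$ the number $\im\nu(\omega_*+\ell s)$ is an eigenvalue of
$\cL(\al,\mu,\e)$ if and only if
\[
q^2+b^2-t^2=0\,.
\]
They have the form
\begin{equation}\label{qtb}
q=\ell s+\cO(\e^2)\,,\qquad t=-\tfrac12m+\cO(\e^2)\,,\qquad b=\e^p(b_0+\e^2b_1)\,,
\end{equation}
where $b_0$ does not depend on $\e$, and $q,t,b_1$ are regular and even in $\e$.
Moreover:
\begin{itemize}
\item[(a)] {\bf Origin.} If $p=2$, then $q=\cO(\rho)$ and $b+t=\cO(\rho^2)$.
\item[(b)] {\bf Leading coupling.} Let $s$ be real. Then $b_0<0$ on $\hat\cM$
except at the tips, and $-b_0\simeq\al^{2p}$ in a neighborhood of the tips. If
$p=2$, then $b_0=-\frac12$ on $\{\rho=0\}$.
\item[(c)] {\bf Tips.} At the tips, for $s=0$, we have $b_1=-\Gamma_p+O(\e^2)$.
If $p\ge3$ we also have $t=\frac p4\e^2+O(\e^4)$ there.
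\end{itemize}
\end{theorem}

This is proved in Sections \ref{secS}--\ref{secC}. Theorem \ref{main} is deduced
from it in Section \ref{secM}.

\part{Reduction and the Benjamin--Feir point}\label{partI}

\section{Perturbative approach to the colliding eigenvalues}\label{secS}

Let $Q$ be the projector which removes the modes $0$ and $p$. If $p\ge3$ let
$\Lambda:=I$. If $p=2$ let $\Lambda$ multiply $e_1$ by $1/\rho$ and fix the other
$e_n$.

\begin{lemma}\label{elim}
{\bf (Non-resonant modes)} The operator $P\Lambda$ is regular and belongs to
$\cF$. For small $\delta,s_0,|\e|$ the operator $QP\Lambda Q:QH^1\to QH^{-1}$ is
invertible. Moreover $P_n>0$ for $0<n<p$, whenever $s$ is real and $\ell>0$.
\end{lemma}

\begin{proof}
The pencil $P$ is regular and in $\cF$ by Propositions \ref{DN} and
\ref{trochoid}. Let $p=2$. On $\{\rho=0\}$ we have $\al=\mu=\omega=0$ and
$e_1=1$, so that $\cG e_1=De_1=0$. Thus $Pe_1=\cO(\rho)$, and $P\Lambda$ is
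regular. Since $\omega=\cO(\rho)$, we also have
$P_1/\rho=1-(\mu-\omega)^2/\rho=1+\cO(\rho)$.

For any $p$, the operator $QP\Lambda Q$ is diagonal at $\e=0$. By Lemma
\ref{mclean}($ii$) and the last formula, its entries do not vanish on the compact
set $\hat\cM\times\{s=0\}$, and those with $0<n<p$ are positive. They grow like
$n^2$. The lemma follows by continuity.
\end{proof}

We can therefore define the regular $2\times2$ matrix
\begin{equation}\label{S}
S_{ij}:=\big\langle Pe_j-P\Lambda(QP\Lambda Q)^{-1}QPe_j\,,\,e_i\big\rangle\,,
\qquad i,j\in\{0,p\}\,.
\end{equation}
For $\ell>0$ the factors $\Lambda$ cancel, and $S$ is the Schur complement of $P$
on the modes $0,p$. Hence $S$ is symmetric, it is real for real $s$, and
$\det S=0$ exactly when $P$ has a kernel. On $\cM^{(p)}$, for $s=0$, we have
$\omega-\omega_0^-=2\sqrt{\kappa_0}>0$ and $\omega_p^+-\omega=2\sqrt{\kappa_p}>0$.
So we may define $q,t,b$ by
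\begin{equation}\label{NSN}
NSN=:\begin{pmatrix}t-q&b\\ b&t+q\end{pmatrix},\qquad
N:=\diag\big((\omega-\omega_0^-)^{-1/2},\,(\omega_p^+-\omega)^{-1/2}\big)\,.
\end{equation}
The determinant of this matrix is $-(q^2+b^2-t^2)$. At $\e=0$ the matrix is
\[
\diag(\omega_0^+-\omega,\ \omega-\omega_p^-)
=\diag(-\tfrac12m-\ell s,\ -\tfrac12m+\ell s)\,.
\]
Since $P\in\cF$, the diagonal entries of $S$ are even in $\e$, and $S_{p0}$ is
$\e^p$ times an even function. This proves \eqref{qtb}.
\\[1mm]
{\bf Symmetries.} The functions $q,t,b$ are even in $\al$. The reflection
$\tau\mapsto-\tau$ changes $(k,s)$ into $(-k-p,-s)$ and exchanges the modes $0$
and $p$. Thus it preserves $t$ and $b$, and changes the sign of $q$. It also
exchanges the two tips.

\section{The Benjamin--Feir point}\label{secBF}

\begin{proof}[Proof of Theorem \ref{reduced}(a)]
Let $p=2$ and let $s$ be real, which suffices by analyticity. After factoring out
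$e^{\im\mu\tau}$, the pencil acts on periodic functions, and $e_0,e_1,e_2$ become
$e^{-\im\tau},1,e^{\im\tau}$. Near the origin $P$ is analytic in
$(\omega,\mu,\al^2,\varkappa,\e)$, with $\varkappa=\rho$.
\\[1mm]
{\sc Step 1: the translation mode.} Take $\omega=\mu=\al=\varkappa=0$. The
function $V-\im B$ is the trace of the bounded holomorphic function
$\Phi_x-\im\Phi_z$. By \eqref{GD} it is annihilated by $\cG+D$, and taking real
parts gives $\cG V=B'=-\nu Y''$. On the other hand $V'=-\nu X''=\nu gY'$, so that
$Dg^{-1}DV=-\nu Y''$. Hence $PV=0$. The same holds for any small $\varkappa$.
Indeed $\varkappa$ enters the definition \eqref{form} of $\cG$ only through the
mean of the extension on $\{z=-1\}$, and the extension $\Phi_x$ of $V$ has zero
mean there.

The function $V=\e\cos\tau+O(\e^2)$ is even. Dividing it by its first Fourier
coefficient, we get an even function $v$, analytic in $\e$, whose coefficients on
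$e_0$ and $e_2$ equal $1$. By Taylor's formula
\[
Pv=\omega\,y_1+\mu\,y_2+\cO(\rho^2)\,,
\]
with $y_1,y_2$ depending only on $\e$. The reflection $\tau\mapsto-\tau$ changes
the signs of $\omega$ and $\mu$, so $y_1$ and $y_2$ are odd functions. Therefore
\begin{equation}\label{Pv}
Pv=\cO(\rho)\,,\qquad \langle Pv,v\rangle=\cO(\rho^2)\,,\qquad
\langle Pv,e_1\rangle=\cO(\rho^2)\,.
\end{equation}
{\sc Step 2: the Schur complement.} Put $\xi:=(QP\Lambda Q)^{-1}QPv=\cO(\rho)$
and $u:=v-\Lambda\xi$. Then $QPu=0$, and the coefficients of $u$ on $e_0,e_2$
equal $1$. Thus, with $\mathbf 1:=(1,1)$, the vector $S\mathbf 1$ lists the
coefficients of $Pu=Pv-(P\Lambda)\xi$ on $e_0,e_2$. In particular
$S\mathbf 1=\cO(\rho)$. Moreover
\[
\mathbf 1\cdot S\mathbf 1=\langle Pu,v\rangle
=\langle Pv,v\rangle-\langle\Lambda\xi,Pv\rangle=\cO(\rho^2)
\]
by \eqref{Pv}, because $\Lambda\xi$ is $\cO(1)$ on $e_1$ and $\cO(\rho)$ on the
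other modes. Finally $N=2^{-1/2}I+\cO(\rho)$. So $NSN\mathbf 1=(t+b-q,\,t+b+q)$
is $\cO(\rho)$, and $2(t+b)=N\mathbf 1\cdot SN\mathbf 1$ is $\cO(\rho^2)$.
\end{proof}

\part{McLean instabilities}\label{partII}

\section{The coupling coefficient}\label{secC}

\subsection{Sign of the leading term}

\begin{lemma}\label{rec}
{\bf (Recursion)} The numbers $\gamma_{ln}:=-\cG^\sharp_{ln}$, $l>n$, satisfy
\begin{equation}\label{recursion}
\big(\kappa_l+\kappa_n-(l-n)\big)\,\gamma_{ln}
=\al^2\delta_{l,n+1}+\sum_{n<j<l}\gamma_{lj}\gamma_{jn}\,.
\end{equation}
In particular they are all positive if $\al\ne0$.
\end{lemma}

\begin{proof}
By Proposition \ref{trochoid} the top parts of \eqref{GE} are
\[
(\cG^\sharp+D)E^\sharp=E^\sharp(\kappa+D)\,,\qquad
(\cG^\sharp-D)E^\sharp=(1-w)E^\sharp(\kappa-D)\,.
\]
Since $\kappa^2-D^2=\al^2$ and $E^\sharp$ is invertible, they imply
\[
(\cG^\sharp-D)(\cG^\sharp+D)=\al^2(1-w)\,.
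\]
The diagonal of $\cG^\sharp$ is $\kappa$, and the entry $(l,n)$ of this identity
is \eqref{recursion}. If $\al\ne0$, then $\kappa_l+\kappa_n>|k_l|+|k_n|\ge l-n$.
Positivity follows by induction on $l-n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reduced}(b)]
Since $g^\sharp=1$, the matrix $P^\sharp$ has diagonal entries $P_n$, and entries
$-\gamma_{ln}$ below the diagonal. For $\ell>0$ its Schur complement gives
\begin{equation}\label{b0}
b_0=-N_{00}N_{pp}\sum_{j\ge1}\ \sum_{0=n_0<n_1<\dots<n_j=p}
\frac{\gamma_{n_jn_{j-1}}\cdots\gamma_{n_1n_0}}{P_{n_1}\cdots P_{n_{j-1}}}\,.
\end{equation}
The denominators are positive by Lemma \ref{elim}. Hence $b_0<0$ whenever
$\al\ne0$.

Near a tip the numbers $k_0,\dots,k_p$ have the same sign and stay away from $0$.
So the factor on the left of \eqref{recursion} is $\simeq1$ for $0\le n<l\le p$.
By induction $\gamma_{ln}\simeq\al^{2(l-n)}$, and thus $-b_0\simeq\al^{2p}$.

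Finally let $p=2$, and let $\rho\to0$ along a ray with $\sin\theta\ne0$. Then
$\kappa_1=\rho$, $\kappa_0=1-\mu+\frac12\al^2+O(\rho^3)$ and
$\kappa_2=1+\mu+\frac12\al^2+O(\rho^3)$. By \eqref{recursion},
\[
\gamma_{10}\sim\frac{\al^2}{\rho-\mu}\,,\qquad
\gamma_{21}\sim\frac{\al^2}{\rho+\mu}\,,\qquad
\gamma_{21}\gamma_{10}\sim\al^2\,,\qquad \gamma_{20}\to1\,.
\]
Since $P_1\sim\rho$ and $N_{00}N_{22}\to\frac12$, formula \eqref{b0} gives
$b_0\to-\frac12$. By continuity $b_0=-\frac12$ on the whole circle.
\end{proof}

\subsection{The tips}

By symmetry we consider the tip $\al=0$, $k=(p-1)^2/4$, and we take $s=0$. Then
\[
\omega=\tfrac14(p^2-1)\,,\qquad \sigma_n:=k_n-\omega=n-\tfrac12(p-1)\,,\qquad
N^2=\diag\big(\tfrac1{p-1},\tfrac1{p+1}\big)\,.
\]
Let $r$ be the largest index with $k_r<0$. Thus $r=-1$ if $p=2$, and $r\le-2$ if
$p\ge3$. Set $\cH:=\cG-D$.

\begin{lemma}\label{hankel}
For $l,n\ge r$ we have
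\[
\cH_{ln}=\e^{l+n-2r}\big(2|k_r|\,h_lh_n+O(\e)\big)\,,\qquad\text{where}\qquad
\sum_{j\ge0}h_{r+j}w^j=(1-w)\,e^{|k_r|w}\,.
\]
\end{lemma}

\begin{proof}
The entries of the diagonal matrix $\kappa-D$ are $2|k_n|$ for $n\le r$, and $0$
for $n>r$. By \eqref{GE} the symmetric matrix $E^\top\cH E=\kappa-D+O(\e)$ has
zero columns, hence zero rows, for the indices $n>r$. Multiply it on the left and
on the right by the transpose of $E^{-1}$ and by $E^{-1}\in\cF$. This gives the
stated expansion, with $h_n$ the coefficient of $\e^{n-r}$ in $(E^{-1})_{rn}$. In
particular $h_r=1$. Hence the columns $n>r$ of $\cH^\sharp$ vanish, and its
column $r$ has the entries $2|k_r|h_l$.

Now compare the columns $r$ in $\cH^\sharp E^\sharp=(1-w)E^\sharp(\kappa-D)$.
Since $\phi_r=e^{\im k_rZ}$ and $Z\equiv\tau+\im w$, the column $r$ of $E^\sharp$
is $e^{|k_r|w}e_r$. This identifies the $h_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reduced}(c)]
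The function $g$ is even. By Proposition \ref{trochoid} the $j$-th Fourier
coefficient of $1-g^{-1}$ is therefore $\e^{|j|+2}/|j|!+O(\e^{|j|+4})$. Thus
\begin{equation}\label{Ptip}
P_{ln}=(k_n-\sigma_n^2)\,\delta_{ln}+\cH_{ln}
+\sigma_l\sigma_n\frac{\e^{|l-n|+2}}{|l-n|!}+O(\e^{|l-n|+4})\,.
\end{equation}
The Neumann series writes $S_{ij}$ as a sum over the paths from $j$ to $i$ whose
intermediate indices differ from $0$ and $p$. A step $n\to l$ contributes the
entry $(l,n)$ of $P-P|_{\e=0}$, and an intermediate index $n$ contributes
$-1/P_n$. A step has order at least $|l-n|$ in $\e$. It has order at least
$|l-n|+2$ if $l=n$, or if $l,n>r$, by \eqref{Ptip} and Lemma \ref{hankel}.
\\[1mm]
{\sc Case $p\ge3$.} A path with two or more steps has order at least $|i-j|+4$.
Indeed, either it reaches an index $\le r\le-2$, or each of its steps costs two
extra orders. Also $\cH_{ij}=O(\e^{|i-j|+4})$ for $i,j\in\{0,p\}$. Hence
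\[
S_{ij}=\sigma_i\sigma_j\frac{\e^{|i-j|+2}}{|i-j|!}+O(\e^{|i-j|+4})\,,\qquad
\sigma_0=-\frac{p-1}2\,,\quad\sigma_p=\frac{p+1}2\,.
\]
By \eqref{NSN}, $b=-\Gamma_p\e^{p+2}+O(\e^{p+4})$ and
$2t=(\frac{p-1}4+\frac{p+1}4)\e^2+O(\e^4)$.
\\[1mm]
{\sc Case $p=2$.} Here $|k_{-1}|=\frac34$ and $P_{-1}=\frac34-\frac94=-\frac32$.
Lemma \ref{hankel} gives $h_{-1}=1$, $h_0=-\frac14$ and
$h_2=\frac9{128}-\frac9{32}=-\frac{27}{128}$. The only paths from $0$ to $2$ of
order at most $4$ are $0\to2$ and $0\to-1\to2$. So the coefficient of $\e^4$ in
$S_{20}$ is
\[
\frac{\sigma_0\sigma_2}2+\frac32h_0h_2-\frac{(\frac32h_2)(\frac32h_0)}{P_{-1}}
=-\frac38+3\cdot\frac{27}{512}=-\frac{111}{512}\,.
\]
Multiplying by $N_{00}N_{22}=1/\sqrt3$ gives $-\Gamma_2$.
\end{proof}

\begin{remark}
As a check, evaluate \eqref{recursion} and \eqref{b0} for $p=3$, at $s=0$ and at
a point of $\cM^{(3)}$ with $\mu=0$, where $\al^2\approx2.7275$. The result is
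$b_0\approx-0.4948$. This matches the semi-axis $(4.085)^{-1/2}\e^3$ of the isola
found in \cite{CNS}.
\end{remark}

\section{Perturbed McLean curves}\label{secM}

The spectrum is even in $\e$, so we assume $\e>0$. Fix neighborhoods of the tips
in which $-b_0\simeq\al^{2p}$ and $-b_1\simeq1$, for $s$ and $\e$ small. On the
rest of $\hat\cM$, which is compact, $b_0$ is negative. After reducing $s_0$,
$\delta$ and $\e$, we thus have for real $s$
\begin{equation}\label{sign}
-b\simeq\e^p(\e^2+\al^{2p})\quad\text{near the tips}\,,\qquad
-b\simeq\e^p\quad\text{in the rest of }\hat K\,.
\end{equation}
In particular $b<0$ throughout $\hat K$. From now on $s_0$ is fixed, $\delta$ is
small with respect to $s_0$, and $\e$ is small with respect to $\delta$.

\subsection{Instability criterion}

By \eqref{qtb} and Theorem \ref{reduced}(a), the functions
\[
\hat q:=\frac q\ell=s+\cO(\e^2)\,,\qquad
\varphi_+:=\frac{b+t}{\ell^2}=-\frac m{2\ell^2}+\cO(\e^2)\,,\qquad
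\varphi_-:=b-t=\frac m2+\cO(\e^2)
\]
are regular. Dividing the reduced equation by $\ell^2$ we get $F=0$, where
\[
F:=\hat q^2+\varphi_+\varphi_-=s^2-\frac{m^2}{4\ell^2}+\cO(\e^2)\,.
\]
Note that $|m|/\ell\lesssim\sqrt\delta$, because $|m|\lesssim\rho^2$ when $p=2$.
In $|s|\le s_0/2$ the function $F$ has exactly one critical point
$s_*=\cO(\e^2)$. It is real, and it is the minimum point of $F$ on the real
diameter. Let $\Delta:=F(s_*)$.

\begin{lemma}\label{criterion}
{\bf (Eigenvalues and factorization of $\Delta$)}
For $\ell>0$, the eigenvalues $\im\nu(\omega_*+\ell s)$ with $|s|\le s_0/2$ form a
pair $\lambda_\pm$. The pair is continuous in all the parameters and reduces to
$\im\omega_0^+,\im\omega_p^-$ at $\e=0$. If $\Delta\le0$, then $\lambda_\pm$ are
purely imaginary. If $\Delta>0$, then $\lambda_-=-\overline{\lambda_+}$ and
\begin{equation}\label{Re}
\Re\lambda_+=\ell\sqrt\Delta\,\big(1+O(\e^2)\big)\,.
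\end{equation}
Moreover, let $u_\pm:=\partial_s\varphi_\pm/\partial_s\hat q=\cO(\e^2)$ and
$\beta:=1+\sqrt{1+u_+u_-}$. Then, with all functions evaluated at $s_*$,
\begin{equation}\label{factor}
\Delta=\varphi_+\varphi_-+\tfrac14(u_+\varphi_-+u_-\varphi_+)^2
=\tfrac14\beta^2\,d_+d_-\,,\qquad
d_\pm:=\varphi_\pm+\frac{u_\pm^2}{\beta^2}\,\varphi_\mp\,.
\end{equation}
\end{lemma}

\begin{proof}
We have $F=\Delta+\varsigma^2$, where
\[
\varsigma:=(s-s_*)\Big(\frac{F(s)-F(s_*)}{(s-s_*)^2}\Big)^{1/2}=s+\cO(\e^2)
\]
is an analytic coordinate which is real for real $s$. Since $\Delta$ is small,
the zeros of $F$ are the two points $\varsigma=\pm\sqrt{-\Delta}$. They are real
if $\Delta\le0$. Otherwise they are complex conjugate, with
$|\operatorname{Im}s|=\sqrt\Delta\,(1+O(\e^2))$. This proves the statements on
$\lambda_\pm$.

The equation $\partial_sF=0$ reads $2\hat q=-(u_+\varphi_-+u_-\varphi_+)$, which
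gives the first equality in \eqref{factor}. The second one follows by expanding
$d_+d_-$ and using $u_+u_-=\beta(\beta-2)$.
\end{proof}

At the origin, for $p=2$, the pair extends continuously with $\lambda_\pm=0$.
This is an eigenvalue, since $P1=0$ there. Hence
$\cU_\e=\{\ell>0,\ d_+d_->0\}$. We define
\[
\cM_\pm(\e):=\{d_\pm=0\}\,,\qquad \cT(\e):=\{t|_{s=s_*}=0\}\,.
\]
For $p=2$ these sets are understood as projected from $\hat K$ to $K$. They are
invariant under the two reflections of Section \ref{secS}.

\subsection{Proof of Theorem \ref{main}}

Unless stated otherwise, $t,b,\varphi_\pm$ are evaluated at $s_*$. Note that
$d_\pm=\varphi_\pm+\cO(\e^4)$.
\\[1mm]
{\bf Step 1: the curves for $p\ge3$.} Let $f$ be one of $-2d_+$, $2d_-$, $-2t$.
Then $f-m$ has Lipschitz norm $O(\e^2)$, while $\nabla m\ne0$ in the thin annulus
$K$. So $f$ is strictly monotone on each segment normal to $\cM^{(p)}$, and it
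has exactly one zero there, at distance $O(\e^2)$ from $\cM^{(p)}$. Thus
$\{f=0\}$ is a simple closed curve. By the implicit function theorem it is
analytic, unless $p$ is odd and it passes through a tip. This does not happen,
since $f=-\frac p2\e^2+O(\e^3)$ at the tips by Theorem \ref{reduced}(c).
\\[1mm]
{\bf Step 2: the curve $\cM_+(\e)$ for $p=2$.} The function $m/\rho^2$ is
analytic on $\hat K$. By \eqref{m2} it equals
$\frac14\cos^2\theta-\frac12\sin^2\theta$ on $\{\rho=0\}$. By Lemma \ref{mclean}
its zero set consists of two disjoint arcs, along which its gradient does not
vanish. They end transversally on $\{\rho=0\}$, at the four points where
$\tan^2\theta=\frac12$. Since $-2d_+=m/\rho^2+\cO(\e^2)$, the implicit function
theorem shows that $\{d_+=0\}$ consists of two analytic arcs $O(\e^2)$-close to
these. They project to two simple loops through the origin, one on each side of
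$\{\mu=0\}$. Near an end, $\theta$ is an analytic function of $(\rho,\e)$, and
$|\al|$ can replace $\rho$ as a parameter. So $|\mu|/|\al|=|\cot\theta|$ is
analytic in $(|\al|,\e)$. By symmetry it is the same function at the four ends.
\\[1mm]
{\bf Step 3: the curves $\cM_-(\e)$ and $\cT(\e)$ for $p=2$.} On $\{\rho=0\}$ we
have $t=-b=\frac12\e^2+\cO(\e^4)$, by Theorem \ref{reduced}(a),(b). Hence both
$2d_-$ and $-2t$ have the form
\[
m-\e^2R\,,\qquad R=R_0+\cO(\rho)+\cO(\e^2)\,,
\]
with $R_0=2$ and $R_0=1$ respectively. For $0\le\vartheta\le1$ let
$f_\vartheta:=m-\e^2(1-\vartheta+\vartheta R)$. In a fixed neighborhood of the
origin the bracket exceeds $\frac12$, and $|m|\lesssim\rho^2$. So
$\rho\gtrsim\e$ at every zero of $f_\vartheta$. At such a point the Euclidean
gradients satisfy
\[
|\nabla m|\gtrsim\rho\gtrsim\e\,,\qquad
\e^2|\nabla R|\lesssim\e^2(1+\e^2/\rho)\lesssim\e^2\,,
\]
and therefore $\nabla f_\vartheta\ne0$. The zeros avoid $\partial K$, where
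$|m|=\delta$. They also avoid $K\cap\{\mu=0\}$, where $m\le0$ and $\rho$ is
small. Thus the sets $\{f_\vartheta=0\}$ are compact analytic curves which depend
smoothly on $\vartheta$, and they are all isotopic within $\{\mu\ne0\}$. By Lemma
\ref{mclean}, $\{f_0=0\}=\{m=\e^2\}$ consists of one simple closed curve on each
side of $\{\mu=0\}$. The same is then true of $\cM_-(\e)$ and $\cT(\e)$.
\\[1mm]
{\bf Step 4: relative position.} Let $p\ge2$. On $\cM_-(\e)$ we have
$\varphi_-=-(u_-/\beta)^2\varphi_+$, so that
\[
2b=\ell^2\varphi_++\varphi_-=\Big(\ell^2-\frac{u_-^2}{\beta^2}\Big)\varphi_+\,,
\qquad d_+=\Big(1-\frac{u_+^2u_-^2}{\beta^4}\Big)\varphi_+\,.
\]
Here $\ell\gtrsim\e$, $u_\pm=O(\e^2)$, and $b<0$ by \eqref{sign}. Hence $d_+<0$
on $\cM_-(\e)$. In particular $\cM_+(\e)$ and $\cM_-(\e)$ are disjoint.

Each of $d_\pm$ changes sign across its zero set, and $d_+>0>d_-$ on the outer
boundary $\{m=-\delta\}$ of $K$. So $d_+<0$ exactly inside $\cM_+(\e)$, and
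$d_->0$ exactly inside $\cM_-(\e)$. It follows that $\cM_-(\e)$ lies inside
$\cM_+(\e)$, with one component in each loop if $p=2$. It also follows that
$\cU_\e$ is the nonempty open region between the two curves. Its boundary is
$\cM_+(\e)\cup\cM_-(\e)$.
\\[1mm]
{\bf Step 5: size of the instability.} Since $\Delta$ is the real minimum of $F$,
we have $\ell^2\Delta\le b^2-t^2$, where the right-hand side is evaluated at the
real zero of $\hat q$. By \eqref{qtb} and \eqref{Re} this gives
\[
\Re\lambda_+\lesssim\e^p\qquad\text{and}\qquad |m|\lesssim\e^2
\qquad\text{in }\cU_\e\,.
\]
The closure of $\cU_\e$ contains $\cM_+(\e)$, which converges to $\cM^{(p)}$ by
Steps 1 and 2. Hence $\cU_\e$ converges to $\cM^{(p)}$.

On $\cT(\e)$ we have $\varphi_+=b/\ell^2$, $\varphi_-=b$ and $\ell\gtrsim\e$. So
\eqref{factor} gives
\[
\ell^2\Delta=b^2\Big(1+\tfrac14\big(\ell u_++u_-/\ell\big)^2\Big)
=b^2\big(1+O(\e^2)\big)>0\,.
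\]
Thus $\cT(\e)\subset\cU_\e$, and $\Re\lambda_+=|b|\,(1+O(\e^2))$ on $\cT(\e)$.
Near a tip $\partial_\mu m\ne0$, so $|\al|\le\mathtt d\lesssim|\al|+\e^2$ on
$\cT(\e)$. Now \eqref{growth} follows from \eqref{sign}.

Finally, $t=-\frac12m+O(\e^2)$ changes sign on the axis $\al=0$ within distance
$O(\e^2)$ of each tip. At such a zero $b_0=0$, and $b_1=-\Gamma_p+O(\e^2)$ by
Theorem \ref{reduced}(c) and Lipschitz continuity. This proves \eqref{Gamma} and
completes the proof. \qed

\appendix

\section{Unperturbed McLean curves}\label{appM}

\begin{proof}[Proof of Lemma \ref{mclean}]
($i$) If $\kappa_0=0$ or $\kappa_p=0$, then $m=p-\sqrt p\ne0$. So $m$ is analytic
near its zero set. As a function of $|\al|>0$, it has negative derivative and
tends to $-\infty$. On the axis, $m=p-\sqrt{|k|}-\sqrt{|k+p|}$. For $-p\le k\le0$
this is convex, with minimum $p-\sqrt{2p}$ at $k=-p/2$. The minimum is positive
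if $p\ge3$ and zero if $p=2$. As $k$ moves away from $[-p,0]$, the function
decreases to $-\infty$ with nonzero derivative, and it vanishes at the tips. The
claims on the level sets follow. Formula \eqref{m2} is the Taylor expansion of
$2-(1+\rho^2+2\mu)^{1/4}-(1+\rho^2-2\mu)^{1/4}$.

($ii$) We have
$|\sqrt{\kappa_{n+1}}-\sqrt{\kappa_n}|\le|\kappa_{n+1}-\kappa_n|^{1/2}\le1$.
Equality can hold throughout only if $\kappa_n\kappa_{n+1}=0$. Hence both
sequences $\omega_n^\pm$ are nondecreasing in $n$. Two consecutive terms can
coincide only if $\al=0$ and their common value is $0$. Since
$P_n=(\omega_n^+-\omega)(\omega-\omega_n^-)$ and $\omega=\omega_0^+=\omega_p^-$,
the stated signs follow unless $\al=\omega=0$. At the tips
$|\omega|=(p^2-1)/4\ne0$. At the origin, for $p=2$, we have $P_n=|n-1|-(n-1)^2$.
\end{proof}

\section{Expansion of the Stokes wave}\label{appS}

\begin{proof}[Proof of Proposition \ref{trochoid}]
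{\sc Step 1: the class $\cF$.} At order $\e^j$, the system \eqref{steady} equates
$(\eta_j'+|D|\psi_j,\ \psi_j'-\eta_j)$ to a sum of translation invariant
multilinear expressions in the earlier Taylor coefficients. By induction this sum
has only harmonics $|n|\le j$. The operator on the left is invertible on each
harmonic $|n|\ge2$. So $\eta_j$ and $\psi_j$ have only harmonics $|n|\le j$.
These have the parity of $j$, because $\e\mapsto-\e$ is the translation by $\pi$.
Thus $\eta,\psi,c\in\cF$, and also $V=(\psi_x+c\eta_x^2)/(1+\eta_x^2)\in\cF$. By
Taylor's formula, $\cF$ is preserved by composition with maps $\tau+f$, where
$f\in\cF$ and $f=O(\e)$, and by inversion of such maps. Hence $X-\tau$, $Y$,
$\nu$ and $g$ are in $\cF$. They are analytic in $(\tau,\e)$, and
$Z=\tau+\im w+O(\e^2)$.

This step is all that Appendix \ref{appDN} uses, so \eqref{GE} is available
below.
\\[1mm]
{\sc Step 2: holomorphy.} Take $\al=k=0$ in \eqref{GE}. The function
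$\nu\bar Z'=c-(V-\im B)$ is the trace of a bounded holomorphic function, so
$(\cG+D)\bar Z'=0$ by \eqref{GD}. Since $E^{-1}\in\cF$, we can expand formally
$\bar Z'=\sum_n\mathsf c_n\phi_n$, where $\mathsf c_n$ is $\e^{|n|}$ times a
series in $\e^2$. By \eqref{GE} we get $(|n|+n)\mathsf c_n=0$, so only the terms
with $n\le0$ occur. Write $Z=\tau+\im\zeta$. Then
$\phi_{-j}=e^{-\im jZ}=e^{-\im j\tau}e^{j\zeta}$, and $\mathsf c_{-j}\phi_{-j}$ is
a multiple of $\bar w^j$. Recalling that $\bar Z'=1-\bar w+O(\e^2)$ and
$\e^2=w\bar w$, we obtain, for some constant $a_1$,
\begin{equation}\label{barZ}
\bar Z'\equiv1+a_1w\bar w-\bar w\,e^{\zeta}\pmod{\bar w^2}\,.
\end{equation}
{\sc Step 3: the equations \eqref{ode}.} Here
$D=w\partial_w-\bar w\partial_{\bar w}$. Modulo $\bar w$ we have $\bar Z'\equiv1$
and $\nu\equiv1$, so the second equation in \eqref{ode} gives $g\equiv1$. The
first one then reads $w\partial_wZ'\equiv Z'-1$. Hence $Z'\equiv1-w$ and
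$\zeta\equiv w$.

Modulo $\bar w^2$ we may now replace $\zeta$ by $w$ in \eqref{barZ}. Then
$D\bar Z'\equiv\bar w(1-w)e^w$ and, for some constant $a_2$,
\[
g=\frac{\nu^{-2}-D\bar Z'}{\bar Z'}\equiv1+w\bar w\,(e^w+a_2)\pmod{\bar w^2}\,.
\]
Finally, consider the monomial $w^2\bar w$ in $(D-1)Z'=(g-1)Z'-\nu^{-2}$. Its
coefficient is $0$ on the left. On the right it is the coefficient of $w$ in
$(e^w+a_2)(1-w)$, namely $-a_2$. Hence $a_2=0$.
\end{proof}

\section{Fiber Dirichlet--Neumann operator}\label{appDN}

\begin{proof}[Proof of Proposition \ref{DN}]
For $z\le-1$ the extension of $v$ is
$\phi=\sum_n\phi^{(n)}e^{\im k_nx+\kappa_n(z+1)}$, where $\phi^{(n)}$ are the
Fourier coefficients of $\phi(\cdot,-1)$. Let
$\Omega:=\{0<x<2\pi,\ -1<z<\eta(x)\}$. Green's formula gives
\begin{equation}\label{form}
\langle\cG v,\chi(X,Y)\rangle
=\frac1{2\pi}\int_\Omega\big(\nabla\phi\cdot\nabla\bar\chi+\al^2\phi\bar\chi\big)
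+\sum_n\kappa_n\,\phi^{(n)}\overline{\chi^{(n)}}
\end{equation}
for every quasi-periodic $\chi\in H^1(\Omega)$. Pull back by the map
\[
(\tau,\sigma)\mapsto\big(\tau+(1+\sigma)(X-\tau),\ \sigma+(1+\sigma)Y\big)\,,
\qquad -1\le\sigma\le0\,,
\]
which is the identity on $\sigma=-1$, and factor out $e^{\im k\tau}$. The
right-hand side of \eqref{form} becomes a bounded Hermitian form on the fixed
space $H^1(\T\times(-1,0))$.

The integral term is polynomial in $(\al^2,\mu)$. Its coefficients are analytic
in $\e$, and belong to $\cF$ for each $\sigma$. The sum is diagonal and does not
depend on $\e$. It is analytic in $(\al^2,\mu)$, except that near a point of
$\{0\}\times\Z$ exactly one $\kappa_n$ is singular, being the distance to that
point. We treat this $\kappa_n$ as a free small parameter $\varkappa$.

By Poincar\'e's inequality the form is coercive on the functions vanishing at
$\sigma=0$. By the Lax--Milgram lemma, $\phi$ is then determined by its trace
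$v\in H^{1/2}$ and by \eqref{form} for such test functions, and it depends
analytically on all the parameters. So does $\cG$, by \eqref{form}. At $\e=0$ the
form is diagonal in the Fourier modes, so the Neumann series for $\phi$ shows
that $\cG\in\cF$. The operator $\cG$ is Hermitian because the form is. Its matrix
is real because $\phi\mapsto\overline{\phi(-x,z)}$ preserves the problem and
fixes each $e_n$.
\end{proof}

\end{document}
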